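# Lachlan's classification problem for binary homogeneous structures

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the age of every countable homogeneous structure in a finite binary relational language is the union of a chain of finitely constrained amalgamation classes. It follows that Lachlan's classification problem is decidable for binary languages, as he conjectured. For structures with strong amalgamation and primitive parts we also prove a general non-complication theorem: each is obtained from a finitely constrained amalgamation class by Henson's construction.

## 1 Introduction

This paper concerns the classification of countable homogeneous structures, and settles for binary languages a problem posed by Lachlan in [9]. A relational structure is *homogeneous* if each isomorphism between finite substructures is induced by an automorphism. Complete lists are known for graphs [10], partial orders [15], tournaments [8], directed graphs [1], ordered graphs [2], and multipartite graphs with or without edge colours [5], [12]. Each list needed its own argument. Since Henson [4] found $2^{\aleph_0}$ homogeneous directed graphs, it is not even clear what a classification should mean in general. Lachlan proposed the following test.

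> **Lachlan's problem.** Given a finite relational language $L$ and finite sets $\mathcal A,\mathcal B$ of finite $L$-structures, decide whether some countable homogeneous $L$-structure embeds every member of $\mathcal A$ and no member of $\mathcal B$.

He conjectured that this is decidable. According to Rydval's recent account [14], the conjecture has been verified only in a few special cases, such as those in [11]. We prove it for all *binary* languages, that is, those whose symbols have arity at most 2. This includes all the classes just listed, as well as Cherlin's $n$-graphs.

By Fraïssé's Theorem, countable homogeneous structures $M$ correspond to *amalgamation classes*, by way of the class $Age(M)$ of finite structures embeddable in $M$. (We include amalgamation over the empty structure.) A finite structure is *minimally omitted* from $M$ if it is not in $Age(M)$ but all its proper substructures are. We write $Forb(\mathcal F)$ for the class of finite structures embedding no member of $\mathcal F$. A class is *finitely constrained* if it has this form with $\mathcal F$ finite.

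**Theorem 1.1.** *If $M$ is a countable homogeneous structure in a finite binary language, then $Age(M)$ is the union of an increasing chain of finitely constrained amalgamation classes.*

**Theorem 1.2.** *Lachlan's problem is decidable for finite binary languages $L$, uniformly in $L$. So is the problem of whether a given first order sentence holds in some countable homogeneous $L$-structure.*

Our starting point is the 'non-complication theorem' of Lockett and Truss [12]. It says that for generic coloured multipartite graphs, every obstruction to amalgamation can be traced to omitted triangles. We obtain a theorem of this kind in which the parts may carry any primitive structure.

Let $q,q'$ be types of pairs of distinct points, with the same 1-types. Write $q\to q'$ if every member of $Age(M)$ stays in $Age(M)$ when one pair of type $q$ is changed to type $q'$. Call $q$ *terminal* if $q\to q'$ implies $q'\to q$, and a *Henson type* otherwise. In the generic triangle-free graph, for instance, the non-edge is terminal and the edge is a Henson type. A *Henson clique* is a structure with at least two points, all of whose pairs have Henson types.

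**Theorem 1.3.** *Let $M$ be as in Theorem 1.1. Suppose that $Age(M)$ has strong amalgamation and that $\mathrm{Aut}(M)$ is primitive on each of its orbits. Then all but finitely many structures minimally omitted from $M$ are Henson cliques.*

*Let $\mathcal C_n$ consist of the finite structures whose substructures of size at most $n$ all lie in $Age(M)$. For all sufficiently large $n$, the class $\mathcal C_n\cap Forb(\mathcal H)$ is an amalgamation class for every family $\mathcal H$ of Henson cliques, and $Age(M)$ is one of these classes.*

This pattern is familiar from the known catalogues of examples [2], [6]. Unlike [12], we give no explicit bound on the exceptional constraints.

The duplication of vertices in Sections 4 and 7 is adapted from [12], and the use of Ramsey's Theorem in this subject goes back to [8]. The independence theory of Section 3 is auxiliary. Earlier results of that kind are due to Thomas [17], to Koponen [7] for simple structures, and to Simon [16] and Onshuus and Simon [13] for NIP structures.

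### 1.1 Preliminary results

Fix a countable homogeneous structure $M$ in a finite binary language. Parameter sets and tuples are finite and lie in $M^{eq}$, where $\mathrm{acl}$ and $\mathrm{dcl}$ are also taken. They are *real* if they lie in $M$. Juxtaposition denotes union or concatenation. We write $a\equiv_Ba'$ if some automorphism fixing $B$ takes $a$ to $a'$, and to *move $a$ over $B$* is to replace it by such an $a'$. The hypothesis on the language is used in the following form.

**(Bin)** Two real tuples have the same type if and only if their corresponding pairs of entries do.

We write $a\equiv^s_Ba'$ if $a,a'$ have the same *strong type* over $B$, that is, no $B$-definable equivalence relation with finitely many classes separates them. In that case, for every $c$ there is $c'$ with $ac\equiv^s_Ba'c'$. By $\aleph_0$-categoricity each type splits into finitely many strong types. In particular, the number of strong types of points of $M$ over a real set $B$ is bounded in terms of $|B|$.

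We use the rank of Cherlin and Hrushovski [3, Section 2.2.1]; see also [16, Section 2.4]. A non-empty definable set $X$ has rank at least 0. It has rank at least $n+1$ if there are definable maps $X_1\to X$ and $X_1\to X_2$, where the first is finite-to-one, $X_2$ is infinite, and all fibres of the second have rank at least $n$. The rank of the set of realizations of $\mathrm{tp}(a/B)$ is written $\mathrm{rk}(a/B)$. These sources give the following.

- **(R1)** $\mathrm{rk}(a/B)=0$ if and only if $a\in\mathrm{acl}(B)$. Also $\mathrm{rk}(a/BC)\le\mathrm{rk}(a/B)$.
- **(R2)** For every $C$ there is $a'\equiv_Ba$ with $\mathrm{rk}(a'/BC)=\mathrm{rk}(a/B)$.
- **(R3)** $\mathrm{rk}(ab/B)=\mathrm{rk}(a/Bb)+\mathrm{rk}(b/B)$ when the ranks on the right are finite.

In the definition of rank, take real parameters $c$ for the two maps, a point $e$ of $X_2$ not algebraic over $Bc$, and a point of full rank in its fibre. This gives:

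- **(R4)** If $\mathrm{rk}(a/B)\ge n+1$, there are a real $c$ and $e\in\mathrm{acl}(Bca)\setminus\mathrm{acl}(Bc)$ with $\mathrm{rk}(a/Bce)\ge n$.

The next fact is known (compare [16]).

**Lemma 1.4.** *All ranks are finite.*

*Proof.* For $a\in M$ and real $B$, put $R(B)=\{\mathrm{tp}(a,a'):a'\equiv_Ba\}$. We show by induction that $\mathrm{rk}(a/B)\ge n$ implies $|R(B)|>n$. By (R3) this suffices.

Take $c,e$ as in (R4), and let $N(a)$ be the finite set of conjugates of $e$ over $Bca$. Neumann's Lemma gives $a'\equiv_{Bc}a$ whose corresponding set $N(a')$ is disjoint from $N(a)$. By (R2) there is a real $B'\supseteq Bc$ with $e\in\mathrm{dcl}(B')$ and $\mathrm{rk}(a/B')\ge n$. If $a''\equiv_{B'}a$, then $e\in N(a)\cap N(a'')$, so $\mathrm{tp}(a,a'')\ne\mathrm{tp}(a,a')$ by (Bin). Thus $R(B')\subsetneq R(B)$. ∎

Say that $a$ is *independent* from $c$ over $B$, written $a\perp_Bc$, if $\mathrm{rk}(a/Bc)=\mathrm{rk}(a/B)$. This relation is symmetric, and $a\perp_Bcd$ holds if and only if $a\perp_Bc$ and $a\perp_{Bc}d$. If $a\perp_Bc$, then $\mathrm{acl}(Ba)\cap\mathrm{acl}(Bc)=\mathrm{acl}(B)$. Any tuple can be moved, within its strong type over $B$, to be independent over $B$ from a given set.

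**Lemma 1.5.** *For any $a,B,X$ there is a chain $B=D_0\subseteq\dots\subseteq D_m$, with $a\in\mathrm{acl}(D_m)$ and $D_m\perp_{Ba}X$, in which each step is of one of two kinds:*

1. *$D_{i+1}\perp_{D_i}aX$;*
2. *$D_{i+1}=D_ie$, where $e\in\mathrm{acl}(D_ia)$ and $\mathrm{rk}(e/D_i)=1$.*

*Proof.* If $\mathrm{rk}(a/B)=n+1$, then by (R3) the $c,e$ given by (R4) satisfy $a\perp_Bc$ and $\mathrm{rk}(e/Bc)=1$. Add $c$, then $e$, and repeat. Finally move the whole chain over $Ba$ to be independent from $X$. ∎

## 2 Terminal amalgams

In this section we extend the notion of a terminal type to tuples over a base. All sets and tuples here are real.

Suppose that $a\perp_Bb$. Call $C\supseteq B$ *generic* for $(a,b)$ over $B$ if $C\perp_Bab$. For such $C$, let
$$\Sigma_C=\{\mathrm{tp}(a'b'/B):\ a'\equiv_Ca,\ b'\equiv_Cb,\ a'\perp_Cb'\}.$$
This finite set records the independent amalgams of $Ca$ and $Cb$ over $C$. Note that $C$ is also generic for each such pair $(a',b')$.

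The set $\Sigma_C$ shrinks as $C$ grows, and any two generic sets can be moved over $Bab$ so that their union is generic. So there is a generic set $G$ for which $\Sigma_G$ is contained in every $\Sigma_C$. We call $G$ a *gadget* for $(a,b)$ over $B$.

For $q=\mathrm{tp}(ab/B)$, write $q\to q'$ if $q'\in\Sigma_G$. This relation is reflexive and transitive, and it preserves the types of the two sides over $B$. We say that $q$ is *terminal*, or that $(a,b)$ is *terminal over $B$*, if $q\to q'$ implies $q'\to q$. This terminology always includes the assertion that $a\perp_Bb$.

**Lemma 2.1.**

1. *For any $a,b,B$ there is $a'\equiv_Ba$ such that $(a',b)$ is terminal over $B$.*
2. *If $B'$ is generic for $(a,b)$ over $B$, then $(a,b)$ is terminal over $B$ if and only if it is terminal over $B'$.*
3. *If $(ax,by)$ is terminal over $B$, then so is $(a,b)$.*
4. *If $(a,b)$ is terminal over $B$ and $ax\perp_Bby$, there are $x'\equiv_{Ba}x$ and $y'\equiv_{Bb}y$ such that $(ax',by')$ is terminal over $B$.*

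*Proof.* Part 1 holds because $\to$ is a quasi-order on a finite set.

For part 2, take a gadget over $B$ which contains $B'$ and is also a gadget over $B'$. By (Bin), restriction is then a bijection from the $\to$-successors of $\mathrm{tp}(ab/B')$ to those of $\mathrm{tp}(ab/B)$. The same applies to each successor, so this bijection is an isomorphism of quasi-orders.

For parts 3 and 4, let $Q=\mathrm{tp}(axby/B)$ and $q=\mathrm{tp}(ab/B)$, and take a common gadget $G$. Every independent amalgam of $Ga$ and $Gb$ extends to one of $Gax$ and $Gby$. So restriction maps the successors of $Q$ *onto* those of $q$.

If $Q$ is terminal and $q\to q'$, lift this to $Q\to Q'$. Then $Q'\to Q$, so $q'\to q$. This proves part 3.

If $q$ is terminal, choose a terminal $Q'$ with $Q\to Q'$, and let $q'$ be its restriction. Then $q'\to q$, and this lifts to some $Q'\to Q''$. The type $Q''$ is terminal and extends $q$, which proves part 4. ∎

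Terminal pairs are useful because their type can be imposed in any amalgamation whose base contains a gadget.

**Lemma 2.2.** *Let $(a,b)$ be terminal over $B$, with gadget $G$, and let $C\supseteq B$. Suppose that $a'\equiv_Ga$ and $b'\equiv_Gb$ are each independent from $CG$ over $B$. Then there are $a''\equiv_Ca'$ and $b''\equiv_Cb'$ with $a''\perp_Cb''$ and $a''b''\equiv_Bab$.*

*Proof.* Move $a'$ over $CG$ to be independent from $b'$. Then $\mathrm{tp}(a'b'/B)\in\Sigma_G$, so $\mathrm{tp}(a'b'/B)\to\mathrm{tp}(ab/B)$ by terminality. Now use the fact that $C$ is generic for $(a',b')$. ∎

## 3 Coordinates

If $M$ is imprimitive, Henson's construction may take place on equivalence classes rather than on points. In this section we identify the objects on which it can take place.

### 3.1 Triviality of independence

**Theorem 3.1.**

1. *If $b\perp_Ba$ and $b\perp_Bc$, then $b\perp_Bac$.*
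2. *If $a\not\perp_BA$, then $\mathrm{acl}(Ba)\cap\mathrm{acl}(BA)\ne\mathrm{acl}(B)$.*

*Proof of part 1.* Suppose not. Apply Lemma 1.5 to $c$ over $B$, with $X=ab$. Then $b\perp_BcD_m$ and $b\not\perp_BaD_m$. The first step for which $b\not\perp_BaD_{i+1}$ is of the second kind. With $D=D_i$, it gives
$$a\perp_Db,\qquad \mathrm{rk}(e/D)=1,\qquad e\in\mathrm{acl}(Dab),\qquad e\notin\mathrm{acl}(Da)\cup\mathrm{acl}(Db).$$
These conditions survive if we replace $D,a,b$ in turn by real tuples defining them, each chosen independent from everything else over $D$ and the tuple it replaces. So we may assume that $D,a,b$ are real.

Choose a real $d$ with $e\in\mathrm{dcl}(d)$ and $d\perp_Db$. Choose $b'\equiv_{Dd}b$ such that $(b,b')$ is terminal over $Dd$. Then $(b,b')$ is terminal over $D$ by Lemma 2.1(2), and $b\perp_{De}b'$. After moving $a$ over $Deb$, we can choose $a'$ so that $a'b'\equiv_{De}ab$ and $a'b'\perp_{De}ab$.

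Put $C=Daa'$. Since $a'\perp_De$, we have $a'\perp_Dabe$. Hence $b\perp_DC$ and $e\notin\mathrm{acl}(C)$. Similarly $b'\perp_DC$. As $e\in\mathrm{acl}(Cb)\cap\mathrm{acl}(Cb')$, we have $b\not\perp_Cb'$.

Now apply Lemma 2.2 to $(b,b')$, with a gadget independent from $Cbb'$ over $D$. It gives a pair which is independent over $C$ and which, by (Bin), has the same type over $C$ as $(b,b')$. This is a contradiction.

*Proof of part 2.* Replacing $a$ by a real tuple which defines $Ba$ and is independent from $A$ over $Ba$, we may assume that $a$ is real and $B\subseteq\mathrm{dcl}(a)$.

Apply Lemma 1.5 to $A$ over $B$, with $X=a$. The first step for which $a\not\perp_BD_{i+1}$ has the form $D_{i+1}=D_ie$. Let $b$ be a real tuple defining $D_i$, with $b\perp_{D_i}aA$. Then
$$a\perp_Bb,\qquad a\perp_{BA}b,\qquad e\in\mathrm{acl}(ba)\cap\mathrm{acl}(bA),\qquad e\notin\mathrm{acl}(b).$$

Take $a'\equiv_{be}a$ with $a'\perp_{be}a$, and put $c=aa'$. By part 1, $c\perp_Bb$. Let $f$ code the finite set of conjugates of $e$ over $bc$. These conjugates lie in $\mathrm{acl}(ba)\cap\mathrm{acl}(ba')=\mathrm{acl}(be)$. So $f\in\mathrm{acl}(be)\setminus\mathrm{acl}(b)$, and $f=\varphi(b,c)$ for a $\emptyset$-definable function $\varphi$.

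Take $c'\equiv_{bf}c$ with $c'\perp_{bf}c$. The type of $(c,c')$ generates a $\emptyset$-definable equivalence relation on the realizations of $\mathrm{tp}(c)$. Let $g$ be the class of $c$. It is also the class of $c'$, so $g\in\mathrm{acl}(bf)$. From $c\perp_ab$ we get $g\in\mathrm{acl}(a)$, and then from $a\perp_{BA}b$ we get $g\in\mathrm{acl}(BA)$. It remains to show that $g\notin\mathrm{acl}(B)$.

Take a path $c=c_0,\dots,c_n$, with $n\ge1$, whose steps have the type of $(c,c')$ or $(c',c)$, and such that $c_n\equiv_gc$ and $c_n\perp_gc$. By part 1, $b\perp_Bcc'$. So we can choose $\bar b=b_1\dots b_n$ independent from the path over $B$, with each $b_jc_{j-1}c_j$ conjugate over $B$ to $bcc'$ or $bc'c$. Thus $\varphi(b_j,c_{j-1})=\varphi(b_j,c_j)$.

If $0<j<n$ and $c^*\equiv_{\bar b}c_j$, then $b_jc_jc^*\equiv b_{j+1}c_jc^*$ by (Bin). So an automorphism over $\bar b$ fixes $\varphi(b_j,c_j)$ if and only if it fixes $\varphi(b_{j+1},c_j)$. Hence $\varphi(b_n,c_n)\in\mathrm{dcl}(\bar bc)$, and
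$$\mathrm{rk}(c/g)=\mathrm{rk}(c_n/c)=\mathrm{rk}(c_n/\bar bc)\le\mathrm{rk}(c/bf)<\mathrm{rk}(c/b)=\mathrm{rk}(c/B).$$
Therefore $g\notin\mathrm{acl}(B)$. ∎

From now on we use part 1 without comment.

The sets $\mathrm{acl}(A)$, for finite $A$, form a lattice, in which the chains below any given member have bounded length. By part 2, any two members are independent over their intersection. Given members $X,Y,Z$, the set $X$ is independent from each of $Y$ and $Z$ over $(X\wedge Y)\vee(X\wedge Z)$, and hence from $Y\vee Z$. So the lattice is distributive.

We call its join-irreducible members *coordinates*, and order them by inclusion. The *support* $\mathrm{supp}(A)$ is the finite set of coordinates contained in $\mathrm{acl}(A)$. By Birkhoff's representation of finite distributive lattices,
$$\mathrm{supp}(AB)=\mathrm{supp}(A)\cup\mathrm{supp}(B),\qquad A\perp_BC\iff\mathrm{supp}(A)\cap\mathrm{supp}(C)\subseteq\mathrm{supp}(B).$$
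A coordinate is coded by the finite set of its generators of a fixed type, so we treat it as an element of $M^{eq}$. We write $e^<$ for the set of coordinates strictly below $e$.

**Remark 3.2.** Whether $(a,b)$ is terminal over $B$ depends on $B$ only through $\mathrm{supp}(B)\cap\mathrm{supp}(ab)$. Indeed, if $B'$ gives the same intersection, then $BB'$ is generic over both $B$ and $B'$, and Lemma 2.1(2) applies.

### 3.2 Tight and loose pairs

A pair of coordinates $e,f$ is *tight* if there are real $a,b,B$ such that $(a,b)$ is terminal over $B$ and
$$e\in\mathrm{dcl}(a),\qquad f\in\mathrm{dcl}(b),\qquad e^<\cup f^<\subseteq\mathrm{supp}(B),\qquad e,f\notin\mathrm{supp}(B).$$
Such $e,f$ are distinct and incomparable. A pair of incomparable coordinates which is not tight is *loose*. A *loose clique* is a set of pairwise loose coordinates.

**Lemma 3.3.** *Let $e,f$ be coordinates with $e^<\cup f^<\subseteq\mathrm{supp}(C)$ and $e,f\notin\mathrm{supp}(C)$.*

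1. *There is $e'\equiv_Ce$ such that $e',f$ is tight.*
2. *Suppose that $e,f$ is tight, that $x,y,C$ are real with $x\perp_Cy$, and that $e\in\mathrm{supp}(x)$ and $f\in\mathrm{supp}(y)$. Then there are $x'\equiv_{Ce}x$ and $y'\equiv_{Cf}y$ such that $(x',y')$ is terminal over $C$.*

*Proof.* For part 1, take a real $B$ defining $C$, with $B\perp_Cef$, and real $a,b$ defining $e,f$. Apply Lemma 2.1(1).

For part 2, move witnesses $a,b,B$ to tightness over $ef$ to be independent from $Cxy$. Then $(a,b)$ is terminal over $BC$, and $ax\perp_{BC}by$. By Lemma 2.1(4) and (3), there are $x'\equiv_{BCa}x$ and $y'\equiv_{BCb}y$ such that $(x',y')$ is terminal over $BC$. Both $x'$ and $y'$ are independent from $B$ over $C$, so the pair is terminal over $C$. ∎

For $h\ge2$, let $\mathcal K_h$ be the class of copies of finite sets $A\subseteq M$ such that $\mathrm{supp}(A)$ contains no loose clique of size $h$.

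**Lemma 3.4.** *$\mathcal K_h$ is an amalgamation class.*

*Proof.* Let $A_0\subseteq A_1,A_2\subseteq M$ lie in $\mathcal K_h$. List $\mathrm{supp}(A_1)\setminus\mathrm{supp}(A_0)$ as $e_1,e_2,\dots$ and $\mathrm{supp}(A_2)\setminus\mathrm{supp}(A_0)$ as $f_1,f_2,\dots$, in each case putting smaller coordinates before larger ones.

Take the pairs $(i,j)$ in lexicographic order. At step $(i,j)$, use Lemma 3.3(1) to move $A_1$, with its list of coordinates, over $A_0e_1\dots e_{i-1}f_1\dots f_{j-1}$ so that $e_i,f_j$ becomes tight. The lemma applies because the members of each pair already treated are distinct. These earlier pairs remain tight.

At the end, every loose clique in $\mathrm{supp}(A_1A_2)$ lies within $\mathrm{supp}(A_1)$ or within $\mathrm{supp}(A_2)$. So $A_1\cup A_2\in\mathcal K_h$. ∎

## 4 Twins

Our main task is to show that $\mathcal K_h$ is finitely constrained. This section provides the amalgamation argument needed for that.

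### 4.1 Twins and strong types

A *rooted tuple* is a real tuple $y$ with a distinguished subtuple $y^\circ$, its *root*. It is *free from* $A$ if $y\perp_{y^\circ}A$. For real $A$, this depends only on the types $\mathrm{tp}(y,a)$ for $a\in A$.

Rooted tuples are in *general position* over a real set $S$ if their roots lie in $S$ and each is free from $S$ and from the others. Two such tuples $x,y$ form a *terminal pair* if $(x,y)$ is terminal over $x^\circ y^\circ$.

If $y$ is free from a real set $A$, a *$\rho$-twin of $y$ over $A$* is a tuple $y'\equiv_{Ay^\circ}y$ which is free from $Ay$ and has $\mathrm{tp}(y,y')=\rho$. We call $\rho$ a *twin type* for $y$ if $\rho$-twins exist over every such $A$. The reversed type $\rho^{-1}$ is then also a twin type.

**Lemma 4.1.** *Every rooted tuple $y$ has a twin type. Let $\rho$ be one, and suppose that $y$ is free from a real set $A\supseteq y^\circ$. Then the connected components of the graph defined by $\rho$ on the realizations of $\mathrm{tp}(y/A)$ are the strong types over $A$.*

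*Proof.* The finite non-empty set of types of twins over $A$ shrinks as $A$ grows. The sets from which $y$ is free are closed under unions. So a twin type exists.

The component of $y$ is definable over $Ay$, and also over $Ay'$ for a $\rho$-twin $y'$. So it is algebraic over $A$, and components are unions of strong types.

Conversely, take $y^*\equiv^s_Ay$ with $y^*\perp_Ay$. A $\rho$-twin $y'$ of $y$ over $Ay^*$ satisfies $y'\equiv^s_Ay^*\equiv^s_Ay$. By (Bin), every edge of the graph is conjugate over $A$ to $(y,y')$. ∎

**Lemma 4.2.** *Let $a\perp_Bb$ and $a'\equiv^s_Ba$, with $a$ and $a'$ independent from $c$ over $B$. Let $P$ be a set of types containing $\mathrm{tp}(a,c)$ but not $\mathrm{tp}(a',c)$. Then there are $a_0,a_1,b_1$, independent from $c$ over $B$, such that*
$$a_0b_1\equiv_Bab,\qquad a_0\equiv^s_{Bb_1}a_1,\qquad \mathrm{tp}(a_0,c)\in P,\qquad \mathrm{tp}(a_1,c)\notin P.$$

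*Proof.* Join two realizations of $\mathrm{tp}(ab/B)$ if they agree in one of their two entries, and their other entries have the same strong type over $B$ and the common entry. The component of $ab$ is algebraic over $Ba$ and over $Bb$, and hence over $B$.

So if $a'b'\equiv^s_Bab$, there is a path from $ab$ to $a'b'$. Move it over $Baa'$ to be independent from $c$. Then take a step at which the type of the first entry with $c$ leaves $P$. ∎

### 4.2 The splitting lemma

Think of $v$ as *splitting* a pair of twins if it is related to them differently. The following 'splitting lemma' says that once $v$ splits enough similar pairs, splitting one more places no further restriction on its relation to $x$, provided that $x$ is terminal with these pairs.

**Lemma 4.3.** *Let $x,y_0,y_0',\dots,y_n,y_n',v$ be rooted tuples in general position over $S$. Suppose that:*

1. *for each $i$, the type of $(y_i,y_i')$ is a fixed twin type $\rho$, and $y_i,y_i'$ have the same type over $S$, $x$ and all $y_j,y_j'$ with $j\ne i$;*
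2. *$\mathrm{tp}(y_i,y_j)$ is the same for all $i<j$, $\mathrm{tp}(x,y_i)$ is the same for all $i$, and $(x,y_0)$ is terminal;*
3. *$\mathrm{tp}(v,y_i)=s$ and $\mathrm{tp}(v,y_i')=s'$ for all $i$.*

*Put $B=Sy_0y_1y_1'\dots y_ny_n'$ and*
$$P=\{\mathrm{tp}(z,x):\ z\equiv_{By_0'}v,\ z\text{ free from }x\}.$$
*If $|P|\le n$, then $\mathrm{tp}(u,x)\in P$ for every $u\equiv_Bv$ which is free from $x$.*

*Proof.* We use induction on $n$. The case $n=0$ is vacuous, since $\mathrm{tp}(v,x)\in P$. So let $n\ge1$, and suppose that $\mathrm{tp}(u,x)\notin P$.

*Step 1: we may assume that $u\equiv^s_Bv$.*

Choose $y^*$ with $uy^*\equiv_Bvy_0'$. Take a $\rho$-twin of $y_0$ over $S$, $y_0'$, $y^*$ and all $y_i,y_i'$ with $i\ge1$. It realizes $\mathrm{tp}(y_0'/B)$, and is related by $\rho$ to both $y_0'$ and $y^*$. So $y^*\equiv^s_By_0'$ by Lemma 4.1.

Hence there is $v'$ with $v'y_0'\equiv^s_Buy^*$, and we may take it free from $x$. Replace $v$ by $v'$.

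*Step 2: we find two tuples $w,t$ which agree over two auxiliary sets $D,G$ but differ at $x$.*

By the hypotheses and (Bin), there is a tuple $D_0$ with
$$D_0\,v\,y_1y_1'\dots y_ny_n'\ \equiv\ (Sy_ny_n')\,v\,y_0y_0'\dots y_{n-1}y_{n-1}'.\tag{4.1}$$
Then $v$ is free from $D_0$, so $v\perp_BD_0$. Apply Lemma 4.2 over $B$, with $(a,b,a',c)=(v,D_0,u,x)$. We get $z_0,z_1,D$, independent from $x$ over $B$, with
$$z_0D\equiv_BvD_0,\qquad z_0\equiv^s_{BD}z_1,\qquad\mathrm{tp}(z_0,x)\in P,\qquad\mathrm{tp}(z_1,x)\notin P.$$

Next we choose a gadget $G$ for $(x,y_1)$, independent from $BDx$ over $x^\circ y_1^\circ$, with $y_i\equiv_Gy_i'$ for all $i\ge1$. To do so, start with a gadget independent from $xy_1\dots y_n$ over $x^\circ y_1^\circ$. Take $\rho$-twins of $y_1,\dots,y_n$ in turn, each over $x$, the gadget, the other members of this list and the earlier twins. By (Bin), these twins are conjugate over $xy_1\dots y_n$ to $y_1',\dots,y_n'$. Transfer the gadget by this conjugacy, and then move it over $xy_1y_1'\dots y_ny_n'$ to be independent from $BD$.

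Choose $x'$ with $z_0x'\equiv^s_{BD}z_1x$. Apply Lemma 4.2 over $BD$, with $(a,b,a',c)=(x,G,x',z_0)$, to get $x_0,x_1,G_1$. Let $w$ and $t$ be the images of $z_0$ under automorphisms over $BD$ taking $x_0G_1$ and $x_1G_1$ respectively to $xG$. Then $w$ and $t$ are free from $BDGx$, and
$$w\equiv_{BDG}t,\qquad tD\equiv_BvD_0,\qquad\mathrm{tp}(w,x)\in P,\qquad\mathrm{tp}(t,x)\notin P.\tag{4.2}$$
For $i\ge1$, the tuples $y_i,y_i'$ are free from $DG$ and have the same type over $DG$.

*Step 3: we insert a third twin between $y_i$ and $y_i'$.*

For $i=1,\dots,n$ in turn, let $y_i''$ be a $\rho$-twin of $y_i$ over $SDGxty_0y_i'$, all the other $y_j,y_j'$ with $j\ge1$, and the earlier $y_j''$. Then
$$\mathrm{tp}(y_i,y_i'')=\mathrm{tp}(y_i'',y_i')=\rho,\qquad \mathrm{tp}(t,y_i'')=s.$$

We could instead take $\rho^{-1}$-twins of the $y_i'$, using $w$ in place of $t$ and $y_i$ in place of $y_i'$. These would have type $s'$ with $w$. By (Bin), the two constructions give the same type over $BDGx$. So after moving $w$ over $BDGx$, we may assume that
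$$\mathrm{tp}(w,y_i'')=s'\qquad(1\le i\le n),$$
and that $w$ is free from $t$ and from all the $y_i''$. The conditions (4.2) still hold.

Finally, let $y_0''$ be a $\rho$-twin of $y_0$ over $Sxtw$ and all $y_i,y_i',y_i''$ with $i\ge1$. Note that $y_0''\equiv_{Bx}y_0'$.

*Step 4: we build an instance of the lemma for $n-1$.*

By (4.1), (4.2) and (Bin), there is an automorphism $\sigma$ with
$$t\mapsto t,\qquad D\mapsto Sy_ny_n',\qquad y_{i+1}y_{i+1}''\mapsto y_iy_i''\ \ (0\le i<n),\qquad y_{i+1}'\mapsto y_i'\ \ (1\le i<n).$$
Put $\tilde v=\sigma(w)$ and $\tilde S=Sty_ny_1'\dots y_n'$, and use the pairs $(y_i,y_i'')$ for $0\le i<n$. The set corresponding to $B$ is $\tilde B=Bty_1''\dots y_{n-1}''$.

The definition of $\sigma$ shows that $\tilde v\equiv_{\tilde B}w$ and $\mathrm{tp}(\tilde v,y_0'')=s'$. Move $\tilde v$ over $\tilde By_0''$ to be free from $x$. The new data then satisfy the general position hypothesis and conditions 1–3.

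Let $\tilde P$ be the corresponding set of types. Since $B\subseteq\tilde B$ and $y_0''\equiv_{Bx}y_0'$, we have $\tilde P\subseteq P$.

*Step 5: $\mathrm{tp}(w,x)\notin\tilde P$.*

Otherwise take $w^*\equiv_{\tilde By_0''}\tilde v$ with $\mathrm{tp}(w^*,x)=\mathrm{tp}(w,x)$. By (Bin),
$$t\,w^*x\,y_0''\ \equiv\ t\,w\,x\,y_1''.$$
Now $G$ is a gadget for $(x,y_1'')$, and $t\equiv_Gw$. So there is a gadget $G^*$ for $(x,y_0'')$ with $t\equiv_{G^*}w^*$, and hence with $t\equiv_{BG^*}w^*$.

Choose $y^\sharp$ with $ty^\sharp\equiv_{BG^*}w^*y_0''$. Both $x$ and $y^\sharp$ are free from $BtG^*$. By Lemma 2.2, they can be moved separately over $Bt$ so that the resulting pair has the type of $(x,y_0')$. By (Bin), an automorphism over $B$ takes that pair to $(x,y_0')$.

The image $z$ of $t$ satisfies $z\equiv_{By_0'}v$ and $\mathrm{tp}(z,x)=\mathrm{tp}(t,x)$. So $\mathrm{tp}(t,x)\in P$, contrary to (4.2). This completes Step 5.

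It follows that $|\tilde P|<|P|\le n$. The induction hypothesis, applied to $w\equiv_{\tilde B}\tilde v$, now gives $\mathrm{tp}(w,x)\in\tilde P$. This contradicts Step 5. ∎

## 5 Large minimally omitted structures

The 'clique theorem' is as follows.

**Theorem 5.1.** *For every $h$ there is $N$ with the following property. If $F$ is minimally omitted from $M$, $|F|>N$, and $A\subseteq M$ is a copy of $F$ with one point $z$ removed, then $\mathrm{supp}(A)$ contains a loose clique of size $h$.*

Suppose that this fails for some $h$, and take a sequence of counterexamples whose sizes tend to infinity. We carry out the constructions below for each of them, passing to a subsequence finitely many times. A set is *small* if its size is bounded along the sequence, and *large* if its size tends to infinity.

The plan is to trade points of $A$ for pairs of twins which $z$ is required to split, while keeping the requirements on $z$ inconsistent. Once there are enough such pairs, Lemma 4.3 will show that the requirements are consistent after all.

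### 5.1 Representing coordinates by points

A *prescription* on a family of real tuples assigns to each member $a$ a type for the pair $(z,a)$. It is *realized* if some point $z\in M$ has all these types. The structure $F$ gives a prescription $\pi$ on $A$ which is not realized, although its restriction to every proper subset is.

Starting from the empty set, keep adding a point of $A$ as long as this lowers the rank of a realization of $\pi$ over the set chosen. This gives $B_0\subseteq A$, with $|B_0|\le\mathrm{rk}(M)$, such that for each $a\in A$ every realization of $\pi$ on $B_0a$ is independent from $a$ over $B_0$. From now on a realization $u$ is regarded as the rooted tuple $uB_0$, with root $B_0$.

For each $b\in A\setminus B_0$, choose a realization $u_b$ of $\pi$ on $A\setminus\{b\}$ which is free from $A$. Let $W$ be the set of these, so that $W\perp_{B_0}A$. Put $E=\mathrm{supp}(A)\setminus\mathrm{supp}(B_0)$, and for each $e\in E$ choose $a_e\in A$ with $e\in\mathrm{supp}(a_e)$.

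**Lemma 5.2.** *There are points $\bar e\in M$, for $e\in E$, with the following properties. Here $\hat e$ denotes $\bar e$ together with the root $B_0\cup\{\bar f:f\in E,\ f<e\}$.*

1. *$\mathrm{supp}(\bar e)\setminus\mathrm{supp}(B_0)=\{f\in E:f\le e\}\cup N_e$, where $N_e$ is disjoint from $\mathrm{supp}(AW)$ and from $\mathrm{supp}(\bar f)$ for all $f\ne e$.*
2. *$\bar e\equiv_{B_0W}a_e$.*
3. *If $e,f\in E$ form a tight pair, then $(\hat e,\hat f)$ is terminal.*

*Proof.* To obtain properties 1 and 2, choose the points $\bar e\equiv_{B_0We}a_e$ in turn, each independent over $B_0We$ from $A$ and the earlier ones.

We then treat the tight pairs in non-decreasing order of $|e^<|+|f^<|$. For the pair $e,f$, let
$$C=B_0\cup W\cup\{\bar g:\ g\not\ge e,\ g\not\ge f\}.$$
By Lemma 3.3(2), we may move $\bar e$ over $Ce$ and $\bar f$ over $Cf$ so that $(\bar e,\bar f)$ is terminal over $C$. Then move this pair over $Cef$ to be independent from $A$ and all the other $\bar g$. Properties 1 and 2 still hold. By Remark 3.2, $(\hat e,\hat f)$ is now terminal.

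It remains to check the pairs treated earlier. If such a pair involves neither $e$ nor $f$, its two points have not moved, and it stays terminal by Remark 3.2. If it has the form $e,g$, then $g\not\ge f$ by the order chosen. So $\hat g$ and the root of $\hat e$ lie in $C$, and the type of $(\hat e,\hat g)$ is unchanged. Pairs $f,g$ are similar. ∎

Let $I$ be the disjoint union of $E$ and $A\setminus B_0$. Extend the order of $E$ to $I$ by putting $e<a$ when $e\in\mathrm{supp}(a)$. For $a\in A\setminus B_0$, let $\bar a=a$, and let $\hat a$ be $a$ with the root $B_0\cup\{\bar e:e<a\}$. Thus $\hat a$ is algebraic over its root. By Lemma 5.2(1), for $i,j\in I$,
$$\hat\imath\text{ is free from }\hat\jmath\text{ whenever }j\not\ge i.\tag{5.1}$$
The *level* of $i$ is its number of predecessors in $I$. The levels, and the lengths of the tuples $\hat\imath$, are bounded in terms of $M$ alone.

For a down-set $K$ of $I$, let $[K]$ be the indexed family consisting of $B_0$ and the $\bar\imath$ for $i\in K$. Extend $\pi$ to $[I]$ by prescribing for $\bar e$ the type prescribed for $a_e$. By Lemma 5.2(2), $u_b$ satisfies all of $\pi$ except possibly at $b$ and at those $\bar e$ with $a_e=b$. These exceptional sets of indices are disjoint for different $b$. Hence
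$$\text{if }\pi\text{ is not realized on }[K],\text{ then }|K|\ge|A\setminus B_0|.\tag{5.2}$$
Also, every realization of $\pi$ on $[K]$ is free from $[K]$.

### 5.2 Adding pairs of twins

We proceed in stages. At stage $j\ge0$ we have down-sets $H_j\subseteq J_j$ of $I$, with $H_j$ small and $J_j$ large. For $j\ge1$ we also have:

- a coordinate $e_j$ of greatest level in $J_{j-1}\setminus H_{j-1}$, and the tuple $y_j=\hat e_j$;
- a twin $y_j'$ of $y_j$ over $[J_{j-1}\setminus\{e_j\}]\,T_{j-1}$ for which $\mathrm{tp}(y_j,y_j')$ is a twin type, where $T_j=y_1y_1'\dots y_jy_j'$;
- types $s_j,s_j'$ for $(z,y_j),(z,y_j')$, which make $z$ free from these tuples.

An element of greatest level in $J_j\setminus H_j$ is maximal in $J_j$, since $H_j$ is a down-set.

For a down-set $K\supseteq H_j$, let $\pi_j(K)$ be the prescription consisting of $\pi$ on $[K]$, together with $s_i$ on $y_i$ and $s_i'$ on $y_i'$ for $i\le j$. We require the following.

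- **(S1)** For $j\ge1$, the set $H_j$ contains $H_{j-1}$ and all predecessors of $e_j$, and $J_j\subseteq J_{j-1}\setminus\{e_j\}$.
- **(S2)** $\pi_j(J_j)$ is not realized, but $\pi_j(K)$ is realized for each down-set $K$ with $H_j\subseteq K\subsetneq J_j$.
- **(S3)** For $j\ge1$, $\pi_j(J_j)$ becomes realized if the condition on $y_j'$ is dropped.
- **(S4)** The set of elements of greatest level in $J_j\setminus H_j$ is large.

Condition (S4) can always be arranged last. Take the highest level at which $J_j$ has unboundedly many elements, and add to $H_j$ all elements of $J_j$ of higher level, with their predecessors. Note also that (S1) makes the $e_j$ pairwise incomparable.

**Lemma 5.3.** *The construction can be continued for any fixed number of stages.*

*Proof.* For stage 0, start with $H_0=\emptyset$, and let $J_0$ be a minimal down-set on which $\pi$ is not realized. It is large by (5.2).

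Suppose that stage $j$ is complete. For each element $x$ of greatest level in $J_j\setminus H_j$, use (S2) to choose a realization of $\pi_j(J_j\setminus\{x\})$ which is free from $\hat x$. By (S4) and Ramsey's Theorem, there is a large sequence $x_0,x_1,\dots$ of these elements whose realizations $v_0,v_1,\dots$ have $\mathrm{tp}(v_a,v_b)$ constant for $a<b$.

Put $y=\hat x_0$ and $J=J_j\setminus\{x_0\}$, and let $H$ consist of $H_j$ and the predecessors of $x_0$. By (5.1) and the choice of the earlier twins, $y$ is free from $[J]T_j$. Fix a twin type $\rho$ for $y$.

For each down-set $K$ with $H\subseteq K\subseteq J$, define a graph $\Gamma(K)$ as follows.

- Its vertices are the types $\mathrm{tp}(u,y)$, where $u$ realizes $\pi_j(K)$ and is free from $y$.
- We join $\mathrm{tp}(u,y)$ to $\mathrm{tp}(u,y')$ whenever $u$ is as above, $y'$ is a $\rho$-twin or a $\rho^{-1}$-twin of $y$ over $[J]T_j$, and $u$ is free from $y'$.

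This graph grows as $K$ shrinks. Let $V(K)$ be the vertex set of the component of $\mathrm{tp}(v_0,y)$, and fix $K$ minimal subject to $V(K)=V(J)$.

*Claim. $K$ is large.*

*Proof of claim.* Let $a\ge1$, with $x_a\notin K$. Then $v_a$ realizes $\pi_j(K\cup\{x_0\})$. By (S2), $\mathrm{tp}(v_a,y)$ is not a vertex of $\Gamma(J)$, so it is not in $V(K)$.

Suppose that $v_0$ and $v_a$ have the same strong type over $C=[K]T_j$. Choose $y^*$ with $v_0y^*\equiv^s_Cv_ay$. Lemma 4.1 gives a $\rho$-path from $y$ to $y^*$ through realizations of $\mathrm{tp}(y/C)$, and we may take it independent from $v_0$ over $C$. By (Bin), the types of $v_0$ with the members of this path form a walk in $\Gamma(K)$ from $\mathrm{tp}(v_0,y)$ to $\mathrm{tp}(v_a,y)$. This is impossible.

So $v_0$ and $v_a$ have different strong types over $C$. By (Bin) and the choice of the sequence, the $v_a$ with $x_a\notin K$ then have pairwise different strong types over $C$. If $K$ were small along a subsequence, there would be a large number of strong types over a small set, which is impossible. This proves the claim.

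Since levels are bounded, the set of maximal elements $x$ of $K$ outside $H$ is large. For each of these, minimality of $K$ gives $V(K\setminus\{x\})\supsetneq V(K)$. So $\Gamma(K\setminus\{x\})$ has an edge from some $s\in V(K)$ to some $s'\notin V(K)$. For a large set $X$ of such $x$, the types $s,s'$ and the choice between $\rho$ and $\rho^{-1}$ are the same. Let $y'$ be a corresponding twin.

As $s\ne s'$, we have $y'\ne y$. A tuple which is algebraic over its root has only the identity as a twin type, so $x_0\in E$. Put
$$e_{j+1}=x_0,\qquad y_{j+1}'=y',\qquad s_{j+1}=s,\qquad s_{j+1}'=s',\qquad H_{j+1}=H.$$

The prescription $\pi_{j+1}(K)$ is not realized, since $s$ and $s'$ are not adjacent in $\Gamma(K)$. It becomes realized if we drop the condition on $y'$, and also if we drop any one $x\in X$. Let $J_{j+1}$ be a minimal down-set between $H$ and $K$ on which $\pi_{j+1}$ is not realized. It contains $X$, so it is large, and (S1)–(S3) hold. ∎

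### 5.3 The proof of the clique theorem

*Proof of Theorem 5.1.* Let $n$ bound the number of types $\mathrm{tp}(z,\hat\imath)$. This depends only on $M$.

Colour each pair of stages $1\le i<j$ by $\mathrm{tp}(y_i,y_j)$ and by whether $e_i,e_j$ is tight. Colour each single stage $i$ by the level of $e_i$ and the types $\mathrm{tp}(y_i,y_i')$, $s_i$ and $s_i'$. The number of colours is bounded in terms of $M$.

So after a fixed number of stages, Ramsey's Theorem gives at least $\max(h,n+2)$ stages on which both colourings are constant. Their coordinates are pairwise incomparable, and $\mathrm{supp}(A)$ has no loose clique of size $h$. Hence they are pairwise tight. Choose stages $l>j_0>\dots>j_n$ among them, and put $j=j_0$.

Now $e_l\in J_j\setminus H_j$, and $e_l$ has the same level as $e_j$. So it has greatest level in $J_j\setminus H_j$, and is maximal in $J_j$.

We apply Lemma 4.3 with $x=y_l$ and the pairs $(y_{j_0},y_{j_0}'),\dots,(y_{j_n},y_{j_n}')$. The set $S$ consists of $[J_j\setminus\{e_l\}]$ and the remaining pairs in $T_j$. By (S2), there is a realization $v$ of $\pi_j(J_j\setminus\{e_l\})$, and we take it free from $x$.

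General position follows from (5.1) and the choice of the twins. For condition 1, recall that each $y_i'$ was chosen as a twin over a set containing $[J_j]$, the earlier pairs, and the later tuples $y_k$. For $i<k$ we also have
$$\mathrm{tp}(y_i,y_k')=\mathrm{tp}(y_i,y_k)=\mathrm{tp}(y_i',y_k)=\mathrm{tp}(y_i',y_k').$$
Conditions 2 and 3 follow from the colourings and Lemma 5.2(3).

By (S3), there is $u$ satisfying all of $\pi_j(J_j)$ except the condition on $y_j'$. Lemma 4.3 gives a point which has the type of $u$ with $x$, and the type of $v$ over $S$ and all the pairs. This point realizes $\pi_j(J_j)$, contrary to (S2). ∎

## 6 Effective classification

*Proof of Theorem 1.1.* By Lemma 3.4, the classes $\mathcal K_h$ form an increasing chain of amalgamation classes. Their union is $Age(M)$, since supports are finite.

Let $F$ be a minimal structure outside $\mathcal K_h$. If $F\in Age(M)$, then $|F|\le h$, because a loose clique of size $h$ lies in the support of at most $h$ points. Otherwise $F$ is minimally omitted from $M$, and Theorem 5.1 bounds its size. So $\mathcal K_h$ is finitely constrained. ∎

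*Proof of Theorem 1.2.* For a finite family $\mathcal F$ in a binary language, it is decidable whether $Forb(\mathcal F)$ is an amalgamation class ([9]; see also [12, Section 2.2]). We recall why. It suffices to amalgamate one-point extensions $Ax$ and $Ay$ of a structure $A$. If this fails, then each possible type for $(x,y)$ creates a copy of a member of $\mathcal F$. Keep one such copy for each type, and a point of $A$ distinguishing $x$ from $y$ if there is one. This gives a failure of computably bounded size.

Given $L,\mathcal A,\mathcal B$, run two searches in parallel. Here all classes are required to contain a non-empty structure.

The first search looks for a finite $\mathcal F$ such that $Forb(\mathcal F)$ is an amalgamation class containing $\mathcal A$ and disjoint from $\mathcal B$. By Theorem 1.1 and Fraïssé's Theorem, it succeeds exactly when the answer is yes.

The second search looks for an $n$, at least the size of every member of $\mathcal A\cup\mathcal B$, for which no class of structures of size at most $n$ has all the following properties:

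- it is closed under isomorphism and substructures;
- it contains $\mathcal A$ and is disjoint from $\mathcal B$;
- any two of its members of total size at most $n$ can be amalgamated within it over any common substructure.

By König's Lemma, this search succeeds exactly when the answer is no. So Lachlan's problem is decidable.

Finally, in a homogeneous structure, the truth value of a sentence of quantifier rank $n$ can be computed from the list of its substructures of size at most $n$, since this list determines the possible one-point extensions at each step. There are finitely many candidate lists, and whether a given list occurs is an instance of Lachlan's problem. ∎

## 7 Non-complication

In this section we assume that $Age(M)$ has strong amalgamation, so that $\mathrm{acl}(A)\cap M=A$ for real $A$. We also assume that $\mathrm{Aut}(M)$ is primitive on each orbit.

**Lemma 7.1.** *The coordinates correspond to the points of $M$. A pair of points is tight if and only if its type is terminal in the sense of the introduction.*

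*Proof.* Let $a\in M$. For each maximal $e\in\mathrm{supp}(a)$ there is a conjugate $a'\ne a$ of $a$ over $\mathrm{supp}(a)\setminus\{e\}$. If there were two maximal coordinates, then $a$ would be algebraic over the two corresponding conjugates. So there is exactly one.

Having the same set of non-maximal coordinates is then an invariant equivalence relation on the orbit of $a$, and it is not equality. By primitivity, this finite set of coordinates is invariant under $\mathrm{Aut}(M)$, so it is empty. Thus $\mathrm{supp}(a)$ is a singleton, and distinct points have distinct supports.

Independence of real sets is therefore disjointness outside the base. So the two definitions of $\to$ agree for pairs of points over $\emptyset$. The assertion about tight pairs follows from Lemma 2.1(2) and (3). ∎

*Proof of Theorem 1.3.* For each Henson type $q$, fix a terminal type $q^+$ with $q\to q^+$. To *relax* a pair of type $q$ is to give it type $q^+$. Relaxing preserves membership of $Age(M)$.

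Call a minimally omitted structure *reduced* if relaxing any one of its Henson pairs gives a member of $Age(M)$. If relaxing some pair does not give a member of $Age(M)$, the result is again minimally omitted. So we can always pass to a reduced structure on the same points, keeping all existing terminal pairs.

In what follows, all roots are empty.

*Claim 1. There is $c$ such that no point $x$ of a reduced structure $F$ has terminal type with every point of a Henson clique of size $c$ in $F$.*

*Proof of claim.* Let $n$ be the number of 2-types. If $c$ is large enough, Ramsey's Theorem gives $z,y_0,\dots,y_n$ in the clique such that each of $\mathrm{tp}(y_i,y_j)$ for $i<j$, $\mathrm{tp}(x,y_i)$, and $q=\mathrm{tp}(z,y_i)$ is constant.

Embed $F\setminus\{z\}$ in $M$, and let $S$ consist of its points other than $x$ and the $y_i$. For a fixed twin type $\rho$, add $\rho$-twins $y_0',\dots,y_n'$ in turn, each over all the other points present.

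Prescribe for $z$ its original types with $S$ and $x$, type $q^+$ with each $y_i$, and type $q$ with each $y_i'$. Without the condition on $x$, this is realized: start from $F\setminus\{x\}$, add twins, and relax the pairs $zy_i$. Without the condition on $y_0'$ it is also realized: start instead from $F$ with $zy_0$ relaxed.

By Lemma 4.3, the whole prescription is realized. Then $S$, $x$, $z$ and the $y_i'$ form a copy of $F$ in $M$, a contradiction.

*Claim 2. Let $F$ be reduced, with $|F|\ge4$. Suppose that $xy$ is a terminal pair of $F$ and that $zx,zy$ are Henson pairs. Replace $z$ by two copies $u,w$ related by a twin type, and relax $uy$ and $wx$. The resulting structure $F'$ is minimally omitted.*

*Proof of claim.* Since $F$ is reduced, $F'\setminus\{u\}$ and $F'\setminus\{w\}$ lie in $Age(M)$. For any other point $b$, we obtain $F'\setminus\{b\}$ from $F\setminus\{b\}$ by adding a twin and relaxing, so it too lies in $Age(M)$.

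Suppose that $F'\subseteq M$. Take a copy of $xyz$ in $M$, with a gadget for $xy$ avoiding $z$, and perform the same duplication and relaxation on it. By homogeneity, this gives a gadget $G$ for the pair $xy$ of $F'$ with $u\equiv_Gw$.

Put $S=F\setminus\{x,y,z\}$. By (Bin), $u\equiv_{SG}w$, so there is $y^*$ with $uy^*\equiv_{SG}wy$. Lemma 2.2 moves $x$ and $y^*$ separately over $Su$ to a pair having the type of $xy$. With $S$ and $u$, this pair forms a copy of $F$, a contradiction.

Now let $F$ be minimally omitted, with $|F|\ge4$ and a terminal pair $xy$. Alternately pass to a reduced structure and apply Claim 2. Each application decreases the number of points having Henson type with both $x$ and $y$.

We end with a reduced structure, at least as large as $F$, in which every other point has terminal type with $x$ or with $y$. By Claim 1, it has no Henson clique of size $2c+2$. By Theorem 5.1 and Lemma 7.1, its size is bounded. Thus there is $N\ge3$ such that every minimally omitted structure with more than $N$ points is a Henson clique.

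Let $k$ be the number of 2-types, and let $n\ge kN$. Take one-point extensions $Ax,Ay\in\mathcal C_n$ of a structure $A$. We show that some terminal type for $xy$ gives an amalgam in $\mathcal C_n$.

If not, each terminal type with the appropriate 1-types creates a minimally omitted substructure containing $x$ and $y$. This substructure has at most $N$ points. Let $A'$ consist of the points of $A$ in these substructures. Then $A'x$ and $A'y$ have at most $n$ points, so they lie in $Age(M)$ and have a strong amalgam there. Relaxing $xy$ if necessary gives such an amalgam in which $xy$ is terminal, which contradicts the choice of $A'$.

A terminal pair lies in no Henson clique. So $\mathcal C_n\cap Forb(\mathcal H)$ is an amalgamation class for every family $\mathcal H$ of Henson cliques. Taking $\mathcal H$ to be the minimally omitted structures with more than $n$ points gives $Age(M)$. ∎

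The bounds obtained here depend on $M$ and are not explicit, and the algorithm of Section 6 is an unbounded search. The complexity of Lachlan's problem for binary languages is left open.
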